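# Blocks with equal height zero degrees are nilpotent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Malle–Navarro conjecture for all finite groups and all primes: a block is nilpotent if and only if its height zero characters all have the same degree.

## 1. Introduction

Fix a prime $p$. Call a $p$-block $B$ *EHZD* if all characters in $\mathrm{Irr}_0(B)$ have the same degree. Nilpotent blocks are EHZD [BP2]. Malle and Navarro [MN] conjectured the converse. It was known in the following cases:

* principal blocks, blocks with a normal defect group, and (by Navarro and Robinson) blocks whose degrees are all powers of $p$; see [MN];
* blocks with abelian defect groups, by Okuyama–Tsushima [OT] and Kessar–Malle [KM1];
* blocks of quasi-simple groups, by [MN], Gramain [Gr] and [KM1];
* blocks for which $|\mathrm{Irr}_0(B)|/|D:\mathfrak{foc}(B)|$ is prime to $p$, where $D$ is a defect group. This follows from Kessar–Linckelmann–Navarro [KLN, Theorem 1.1].

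To my knowledge the conjecture was open even for solvable groups, where [MN] relates it to a large orbit problem, and no reduction to simple groups was known.

**Theorem.** *A $p$-block of a finite group is nilpotent if and only if all its height zero characters have the same degree.*

In particular, the character table determines which blocks are nilpotent.

The starting point is the key idea of [KLN]. Cutting a height zero representation by a source idempotent gives a space of dimension prime to $p$. Its determinant extends from the hyperfocal subgroup, and this kills the Clifford obstruction. We use this to show that *degrees* of invariant height zero characters survive in $p$-extensions, even when the characters themselves do not extend. That turns the EHZD condition into a strong divisibility condition on each component.

Sections 3–5 prove the $p$-solvable case without the classification of finite simple groups. Section 7 uses the classification. The tabulated data in §7.2 and Lemma 7.1 are quoted from the literature and have not been recomputed here.

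## 2. Quoted results

We use standard block theory [Na] over a large complete discrete valuation ring $\mathcal O$ with algebraically closed residue field $k$. We write $\chi^\circ$ for the function equal to $\chi$ on $p$-regular elements and zero elsewhere.

**(F1)** [BP2, P1, P2, KP] A nilpotent block with defect group $D$ is a matrix algebra over $\mathcal OD$. So it has one simple module, its height zero characters lift that module, and the projective cover has length $|D|$. Nilpotency is invariant under Morita equivalence and under factoring out central $p$-subgroups. It passes from $B$ to blocks of $p$-local subgroups $N_G(Q)$ inducing to $B$, and to covered blocks of normal subgroups of $p$-power index.

**(F2)** [KP] Suppose $B$ covers a $G$-invariant nilpotent block of $N\trianglelefteq G$. Then $B$ is a full matrix algebra over a block of a central $p'$-extension of a group $L$, where $L/Q\cong G/N$ for a normal $p$-subgroup $Q$.

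**(F3)** [P3] A block covered by a nilpotent block is inertial. In particular, it is nilpotent if its inertial quotient is trivial.

**(F4)** [Mu; NS, Proposition 2.5] Let $B$ cover a block $b$ of $N\trianglelefteq G$. A character $\theta\in\mathrm{Irr}(b)$ lies under a member of $\mathrm{Irr}_0(B)$ if and only if it has height zero and extends to $ND$, for some defect group $D$ of the Fong–Reynolds correspondent of $B$ over $b$.

**(F5)** [BP1] A fusion-stable linear character $\mu$ of a defect group of $B$ gives a permutation $\chi\mapsto\mu*\chi$ of $\mathrm{Irr}(B)$. It multiplies the part of $\chi$ belonging to a Brauer element $(u,e_u)$ by $\mu(u)$. In particular $(\mu*\chi)^\circ=\chi^\circ$.

**(F6)** [KLN, Corollary 2.2], based on work of Díaz–Glesser–Park–Stancu. If $\mathcal F$ is a saturated fusion system on $D$, every $D$-invariant linear character of $\mathfrak{hyp}(\mathcal F)$ extends to $D$.

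**(F7)** We use the known cases listed in Section 1. We also use that a block with a normal defect group is nilpotent if its height zero characters are all irreducible modulo $p$ [MN, Theorem 5.2].

## 3. Two tools

**Proposition 3.1.** *Let $N\trianglelefteq X$ with $X/N$ a $p$-group. Let $b$ be a block of $N$ and let $\theta\in\mathrm{Irr}_0(b)$ be $X$-invariant. Then some $\theta_1\in\mathrm{Irr}_0(b)$ with $\theta_1(1)=\theta(1)$ extends to $X$.*

*Proof.* The idempotent $b$ is also a block of $X$. Let $D$ be a defect group of that block and put $Q=D\cap N$. Then $X=ND$, and $Q$ is a defect group of $b$ in $N$.

Choose a source idempotent $i$ for $X$ inside $(\mathcal ONb)^D$ [KP, 3.9, 3.16], and let $\mathcal F$ be its fusion system. Since $X/N$ is a $p$-group, $\mathfrak{hyp}(\mathcal F)\le Q$. Since $\mathrm{Tr}_D^X(i)$ is a central unit of the block, $|N:Q|\theta(i)/\theta(1)$ is a unit. So $m=\theta(i)$ is prime to $p$.

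Let $\delta$ be the determinant of the character $u\mapsto\theta(ui)$ of $Q$. It is $D$-invariant. By (F6), some linear character $\delta_1$ of $D$ agrees with $\delta$ on $\mathfrak{hyp}(\mathcal F)$. Define a linear character $\mu$ of $Q$ by $\mu^m\delta=\delta_1|_Q$. It is $D$-invariant and trivial on $\mathfrak{hyp}(\mathcal F)$, hence $\mathcal F$-stable.

Each $b$-Brauer element of $N$ is covered by a unique Brauer element of $X$. The latter is conjugate to some $(u,e_u)$ with $u\in Q$, and we assign it the value $\mu(u)$. Covering preserves inclusions of Brauer pairs. So this $X$-invariant function is a stable linear character on a maximal $b$-pair of $N$. By (F5) we obtain an $X$-invariant $\theta_1\in\mathrm{Irr}_0(b)$ of degree $\theta(1)$ with $\theta_1(ui)=\mu(u)\theta(ui)$ for $u\in Q$.

Let $\rho:N\to GL(W)$ afford $\theta_1$. Then $Q$ has determinant $\delta_1|_Q$ on $iW$. Choose $s_x\in GL(W)$, for $x\in D$, implementing conjugation by $x$, with $s_1=1$ and $s_{ux}=\rho(u)s_x$ for $u\in Q$. Each $s_x$ preserves $iW$, and we may normalise so that $\det(s_x|_{iW})=\delta_1(x)$. The resulting factor set on $D/Q$ has trivial $m$-th power. Its cohomology class also has $p$-power order, so it is trivial. ∎

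The next proof uses the device of comparing $(a,b)$ with $(a,a+b)$, which comes from work on base sizes [HP].

**Lemma 3.2.** *Let a $p$-group $P$ act on an $r$-group $R\ne1$, where $r\neq p$ is prime. Let $U$ be a finite $\mathbb F_p[RP]$-module on which $R$ is faithful. Then $|R_v|^2<|R|$ for some $v\in C_U(P)$.*

*Proof.* We first find $v,w\in C_U(P)$ with $R_v\cap R_w=1$, by induction on $|U|$. By coprime action $R$ is faithful on the socle of $U$, and the assertion passes to direct sums. So let $U$ be irreducible.

Suppose $RP$ permutes the summands of $U=U_1\oplus\dots\oplus U_m$ primitively, with $m>1$. If $R$ fixes every summand, apply induction to $R\,N_P(U_1)$ on $U_1$ and take $P$-orbit sums.

Otherwise $R$ induces a regular permutation group, with kernel $R_1$ say, and we may assume that $P$ fixes $U_1$. Induction gives $a,b\in C_{U_1}(P)$ whose joint stabiliser in $R_1$ is trivial on $U_1$. We may take $a\ne0$. The pairs $(a,b)$ and $(a,a+b)$ are not $R_1$-conjugate, since a conjugating element would have order divisible by $p$. By Glauberman's lemma there is a $P$-invariant transversal $T\ni1$ of $R_1$ in $R$. Put
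$$v=\sum_{t\in T}at,\qquad w=a+\sum_{t\in T}bt.$$
An element of $R$ fixing both vectors fixes $U_1$. It therefore lies in $R_1$, and is trivial on every summand.

Now suppose $U$ is primitive. Every abelian normal subgroup of $RP$ inside $R$ spans a field in $\mathrm{End}(U)$, so is cyclic. By P. Hall's theorem on groups of symplectic type, $R'$ is cyclic. Choose such a subgroup $E\ge R'$ maximal, and take $0\ne v\in C_U(P)$. Then $R_v\cap E=1$, so $R_v$ is abelian. The group $EC_{R_v}(E)$ is abelian and normal in $RP$, so $C_{R_v}(E)=1$. Thus $R_v$ embeds in a Galois group and is cyclic. If $R_v=1$, take $w=0$. Otherwise let $M\le R_v$ have order $r$, and take a nonzero $P$-fixed $w\in[U,M]$. This completes the induction.

If $R_v=R$, then $R_w=1$ and we are done. If $R=R_wR_v$, the average of $w$ over $R_v$ is $R$-fixed. If this also holds with $v+w$ in place of $w$, then $v$ is $R$-fixed. So when $R_v<R$, we have $|R_v||R_{w'}|<|R|$ for some $w'\in\{w,v+w\}$. ∎

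## 4. A minimal counterexample

Let $\nu(G)$ be the product of the orders of the non-abelian composition factors of $G$. It does not increase on passing to sections. Suppose $B$ is a non-nilpotent EHZD block of $G$. Put $Z=O_{p'}(Z(G))$, and choose $(G,B)$ with $(\nu(G),|G:Z|,|G|)$ lexicographically minimal. Let $D$ be a defect group and $d$ the common height zero degree.

By Fong–Reynolds, every block covered by $B$ is $G$-invariant. By (F1) and (F2), $O_{p'}(G)=Z$. By minimality, the character $\lambda\in\mathrm{Irr}(Z)$ under $B$ is faithful.

The next construction is a group-theoretic form of Cohen–Montgomery duality.

**Lemma 4.1.** *Let $B$ cover the block $b_N$ of a non-solvable $N\trianglelefteq G$. Let $N\trianglelefteq\tilde N$ with $\tilde N/N$ an abelian $p'$-group. Suppose the action of $G$ on $N$ extends to an action on $\tilde N$ in which $N$ acts by conjugation. Then no block of $\tilde N$ covering $b_N$ is nilpotent. In particular, $b_N$ is not nilpotent.*

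*Proof.* Form $\tilde G=(\tilde N\rtimes G)/\{(x^{-1},x):x\in N\}$. It acts by affine maps on $U=\tilde N/N$, with point stabiliser $G$. Let $W_0$ be the group of $|U|$-th roots of unity, and let $W=W_0\cdot\mathrm{Irr}(U)$, a group of functions on $U$. Put $\hat G=W\rtimes\tilde G$.

Evaluation at $1$ is a character $\epsilon$ of the $p'$-group $W$, with stabiliser $W\rtimes G$. So Fong–Reynolds turns $B$ into a non-nilpotent EHZD block $\hat B$ of $\hat G$, with characters $(\epsilon\chi)^{\hat G}$ for $\chi\in\mathrm{Irr}(B)$.

The subgroup $W_0\times\tilde N$ is normal in $\hat G$, and $(\epsilon\chi)^{\hat G}$ restricts to $(\chi_N)^{\tilde N}$ on $\tilde N$. If the lemma fails, $\hat B$ therefore covers a nilpotent block of $W_0\times\tilde N$. Fong–Reynolds and (F2) then give a counterexample with $\nu\le\nu(G/N)<\nu(G)$. ∎

## 5. Normal $p$-subgroups

**Proposition 5.1.** $O_p(G)=1$.

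*Proof.* Suppose $V=O_p(G)\ne1$. Put $H=G/V$ and use bars for images in $H$. By (F7), $V<D$. Let $\mathcal V$ be the set of linear characters of $V$ that extend to $D$.

For $DC_G(D)\le Y\le G$, let $\mathcal B(Y)$ be the set of blocks of $Y$ with defect group $D$ that induce to $B$. Let $I(Y)$ be the set of their height zero characters, and let $I(Y|v)$ consist of those lying over $v$. By Clifford theory and (F4), $I(Y)$ consists exactly of the characters induced from the sets $I(Y_v|v)$, for $v\in\mathcal V$.

**Step 1.** *For $v\in\mathcal V$, the sets $I(Y_v|v)$ and $I(Y_v|1_V)$ have the same reductions modulo $p$.*

Take a block in $\mathcal B(Y_v)$. Compose an extension of $v$ to $D$ with the transfer $D\to D/D'$ defined by a characteristic biset $\Omega$ of its fusion system. The result is fusion-stable and restricts to $v^{|\Omega|/|D|}$ on $V$. The exponent is prime to $p$, so $v$ has a stable extension $\mu$. Now apply (F5).

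**Step 2.** *Let $v\in\mathcal V$ and $L=G_v/V$. Let $e\in kL$ be the block containing some $\psi\in I(G_v|1_V)$. Then $e^H$ is defined and nilpotent, and $ehe=0$ for $h\in H\setminus L$.*

By Step 1, $\psi^G$ has degree $d$ and all its constituents lie in $B$. One of them has height zero, so $\psi^G$ is irreducible. This applies to all height zero characters of $e$. Hence $e$ and $e^H$ are EHZD with defect group $\bar D$, and both are nilpotent by minimality.

By (F1), the simple module of $e$ induces to the simple module of $e^H$. Its projective cover induces to a projective module of length $|\bar D|$, which must be indecomposable. Both projective modules have endomorphism rings of dimension $|\bar D|$. Thus $ekHe=kLe$, and the double coset decomposition gives the claim.

**Step 3.** *If $V<Q\trianglelefteq D$ and $X=N_G(Q)$, then every block in $\mathcal B(X)$ is nilpotent.*

Let $\psi\in I(X_v|1_V)$ lie in the block $f$ of $X_v/V=N_L(\bar Q)$. Then $e=f^L$ has defect group $\bar D$ and is dominated by a member of $\mathcal B(G_v)$, so Step 2 applies to it. For $h\in\bar X\setminus L$, apply $\mathrm{Br}_{\bar Q}$ to the equation $e\cdot{}^he=0$. This gives $fhf=0$. Hence $fk\bar Xf=k\bar X_vf$, and by comparing ranks the same holds over $\mathcal O$. So $\psi^X$ is irreducible. Its block in $\bar X$ induces to $e^H$, and so is nilpotent.

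With Step 1 we conclude:

> (†) Each member of $I(X)$ has the same reduction as a height zero character in a nilpotent block of $\bar X$ with defect group $\bar D$.

For $Q=D$, (†) and (F7) show that the Brauer correspondent of $B$ is nilpotent. So $B$ has trivial inertial quotient.

For general $Q$, the Brauer correspondent of any $\beta\in\mathcal B(X)$ therefore has just one simple module. By Brauer's first main theorem in $\bar X$, the block $\beta$ dominates only one block with defect group $\bar D$. By (†), $\beta$ is EHZD. Since $X<G$, it is nilpotent.

**Step 4.** *$G$ has no components.*

Let $c$ be the block of $C=C_G(V)$ covered by $B$. It has defect group $R=C_D(V)$. If $R\le V$, then $R$ is central in $C$ and $c$ is nilpotent.

Otherwise apply Step 3 to $Q=VR$. As $C_C(R)=C_G(Q)$, the block $c$ has trivial inertial quotient. Its image in $C/Z(V)\cong\bar C$ is covered by a nilpotent block of $H$, by Step 2 with $v=1_V$. So $c$ is nilpotent by (F3) and (F1).

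In either case $C$ is solvable by Lemma 4.1. Every component of $G$ lies in $C$, so there are none.

**Step 5.** *$H$ has a nilpotent normal $p$-complement.*

Now $F^*(G)=V\times Z$. Every subgroup containing $VZ$ thus has a unique block over $\lambda$, and $D$ is a Sylow subgroup of $G$. By Step 3, $N_G(Q)=D\times Z$ whenever $V<Q\trianglelefteq D$.

Take $z\in Z(\bar D)$ of order $p$. Then $C_H(z)=\bar D\times Z$, so the centraliser of any conjugate of $z$ has a unique block over $\lambda$. Hence any $H$-conjugate of $z$ in $\bar D$ is conjugate to $z$ in the fusion system of the nilpotent block of $H$ from Step 2. It therefore equals $z$.

The centraliser of such a weakly closed central element controls fusion. By Frobenius' theorem, $H=K\rtimes\bar D$ with $K$ a $p'$-group. The element $z$ acts fixed-point-freely on $K/Z$. So $K$ is nilpotent by Thompson's theorem.

**Step 6.** *A contradiction.*

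We have $K>Z$, as $B$ is not nilpotent. Define $\Phi\le V$ by $\Phi Z/Z=\Phi(G/Z)$. By Gaschütz's theorem, $V/\Phi$ is elementary abelian, complemented, and faithful for $H/Z$. So every $D$-fixed character of $V/\Phi$ lies in $\mathcal V$.

For $v\in\mathcal V$, the index $|K:K_v|$ divides $d$. Apply Lemma 3.2 to each Sylow $r$-subgroup of $K/Z$, acting on $\mathrm{Irr}(V/\Phi)$. We get $d_r^2>|K:Z|_r$ for every prime $r$ dividing $|K:Z|$. Thus $d^2>|K:Z|$.

But a character in $I(G|1_V)$ restricts irreducibly to $K$, so $d^2\le|K:Z|$. ∎

Since $F(G)=Z<G$, the group $G$ has a component, and its order is divisible by $p$. Running the argument within the class of $p$-solvable groups therefore proves the Theorem for that class.

## 6. Divisibility conditions on a component

Let $S=S_1,\dots,S_n$ be a conjugacy class of components of $G$. Let $b_i$ be the block of $S_i$ under $B$, and write $b=b_1$. Put
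$$N=S_1\cdots S_n,\qquad C=C_G(N),\qquad A=N_G(S)/SC_G(S)\le\mathrm{Out}(S).$$
Then $Z(S)\le Z$ is a cyclic $p'$-group centralised by $A$, and $b$ lies over a faithful character of it. The block $b$ is $A$-invariant, and it is not nilpotent by Lemma 4.1.

Call $\theta\in\mathrm{Irr}_0(b)$ *admissible* if it is fixed by some Sylow $p$-subgroup of $A$. Given such a $\theta$, take one $S_i$ from each $D$-orbit of components. Choose a $G$-conjugate of $\theta$ on $S_i$ fixed by $N_D(S_i)$, and transport it by $D$. This produces a $D$-invariant height zero character $\Theta$ of $N$, of degree $\theta(1)^n$.

By (F4), we may also fix a height zero character $\Theta_0\gamma$ of the central product $NC$ that lies under $B$ and extends to $NCD$.

We use repeatedly that $\ell^n\nmid n!$ for every prime $\ell$.

**Lemma 6.1.** *If $\theta,\theta'$ are admissible, then $\theta'(1)$ divides $|A|\theta(1)$.*

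*Proof.* Apply Proposition 3.1 to $\Theta\gamma$ and $NC\trianglelefteq NCD$, and then apply (F4). Some member of $\mathrm{Irr}_0(B)$ lies over a character of $NC$ of degree $\theta(1)^n\gamma(1)$. Hence $d=m\,\theta(1)^n\gamma(1)$, where $m$ divides $|G:NC|$, which divides $|A|^nn!$. The same holds for $\theta'$. So $\theta'(1)^n$ divides $(|A|\theta(1))^nn!$. ∎

Some small cases need a refinement. Its proof uses the tensor induction technique of [NS] and Dade's graded centraliser algebra [Da].

**Lemma 6.2.** *Let $\theta,\theta'$ be admissible.*

*(a) Suppose $A_\theta=A_{\theta'}$. Let $A_1\trianglelefteq A$ have cyclic Sylow subgroups and index prime to $p$. Then $\theta'(1)$ divides $|A:A_1|\theta(1)$.*

*(b) If $|A|=2\ne p$ and $A_{\theta'}=1$, then $\theta'(1)$ divides $\theta(1)$.*

*Proof.* We begin with a general construction. Let $NC\le Y\le G$ fix two characters $\Theta=\prod\theta_i$ and $\Theta'=\prod\theta_i'$, with $\theta_i,\theta'_i\in\mathrm{Irr}(b_i)$. Put $Y_i=N_Y(S_i)$, and assume that each $Y_i/S_iC_Y(S_i)$ has cyclic Sylow subgroups.

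These quotients have trivial Schur multiplier. So $Y_i$ has projective representations associated with $\theta_i$ and $\theta'_i$ that have the same factor set, with root of unity values, and give the same scalars on $C_Y(S_i)$. Let $\omega_i(x),\omega_i'(x)\in k$ be the reductions of the scalars by which they represent the $S_i$-class sum of $x\in Y_i$.

The $Y_i/S_i$-graded algebra $C_{kY_ib_i}(S_i)$ has local identity component. So its homogeneous elements are invertible or nilpotent. Hence $\omega_i$ and $\omega_i'$ have the same zeros, and elsewhere their ratio is given by an invariant linear character of a normal subgroup of $Y_i/S_iC_Y(S_i)$. That character extends, since the Sylow subgroups are cyclic. After twisting by an extension, $\omega_i=\omega'_i$.

Tensor induction, from one $Y_i$ in each orbit, gives projective representations $\mathcal P,\mathcal P'$ of $Y$ associated with $\Theta,\Theta'$. They have the same factor set and give the same scalars on $C$. For $N\le J\le Y$, the rule
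$$\phi=\mathrm{tr}(\mathcal P\otimes\rho)\ \longmapsto\ \phi'=\mathrm{tr}(\mathcal P'\otimes\rho)$$
is a bijection $\mathrm{Irr}(J|\Theta)\to\mathrm{Irr}(J|\Theta')$. These bijections commute with restriction and send $\Theta\gamma$ to $\Theta'\gamma$.

If $J$ normalises every $S_i$, then $\phi$ and $\phi'$ lie in the same block. Indeed, the central character of $\phi$ at the class of $x$ reduces to $\prod_i\omega_i(x)$ times a $p$-integral factor, and that factor is the same for $\phi'$.

Now let $\Theta,\Theta'$ be built from $\theta,\theta'$. In both (a) and (b), the Sylow $p$-subgroups of $A$ are cyclic. Comparing with $\Theta_0$ for $Y=NCD$ shows that $\Theta\gamma$ and $\Theta'\gamma$ extend to $NCD$. So both lie under members of $\mathrm{Irr}_0(B)$.

(a) Build $\Theta$ and $\Theta'$ using the same conjugating elements, so that $G_\Theta=G_{\Theta'}$. Let $M\trianglelefteq G$ consist of the elements that normalise each $S_i$ and induce on it an element of the corresponding conjugate of $A_1$. Then $|G:M|$ divides $|A:A_1|^nn!$.

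Let $\xi\in\mathrm{Irr}(G_\Theta|\Theta)$ induce to a member of $\mathrm{Irr}_0(B)$, and let $\phi\in\mathrm{Irr}(M_\Theta)$ lie under $\xi$. By (F4), $\phi$ has height zero and extends to $Y=M_\Theta D_1$ for a suitable defect group $D_1$.

The construction applies to this $Y$. It gives $\phi'$ of height zero in the block of $\phi$, extending to $Y$. By (F4), $\phi'$ lies under a height zero character $\xi'$ in the block of $\xi$. Then $(\xi')^G\in\mathrm{Irr}_0(B)$, so $\xi'(1)=\xi(1)$. Thus $(\theta'(1)/\theta(1))^n=\phi'(1)/\phi(1)$ is a ratio of divisors of $|G:M|$, which proves (a).

(b) Put $M=\bigcap_i N_G(S_i)$. Then $M_{\Theta'}=NC$, so $|M:NC|\theta'(1)^n\gamma(1)$ divides $d$. Also $d$ divides $|G:NC|\theta(1)^n\gamma(1)$, and $|G:M|$ divides $n!$. ∎

## 7. Eliminating the quasi-simple groups

We regard $A_5$, $A_6$, $L_3(2)$ and $U_4(2)$ as $L_2(5)$, $L_2(9)$, $L_2(7)$ and $PSp_4(3)$. We regard $L_4(2)$ as alternating and the Tits group as sporadic. Fix a Sylow $p$-subgroup $P$ of $A$.

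### 7.1 Principal blocks

Suppose $b$ is principal. Then $S$ is simple, and $p$ divides $\sum_{\theta\in\mathrm{Irr}(b)}\theta(1)^2$. Counting $P$-orbits, as in the argument of Isaacs used in [KLN], gives an admissible $\theta\ne1_S$. By Lemma 6.1, $\theta(1)$ divides $|\mathrm{Out}(S)|$. But every nontrivial character degree of a simple group exceeds the order of its outer automorphism group [LS, At]. So $b$ is not principal.

### 7.2 Alternating groups, sporadic groups and exceptional covers

Since $A$ centralises the cyclic group $Z(S)$, we have $|A|\le2$ unless $S=2.L_3(4)$, where $|A|$ divides $4$ [At]. The faithful blocks of positive defect of $2.L_3(4)$ have degree sets $\{10,28,64,70\}$, $\{28,36,64\}$ and $\{10,36,64,90\}$, for $p=3,5,7$ respectively. Each contradicts Lemma 6.1.

If $A=1$, then $b$ is EHZD by Lemma 6.1, hence nilpotent by (F7). So $|A|=2$.

**Suppose $p=2$.** By Lemma 6.1, all $A$-invariant members of $\mathrm{Irr}_0(b)$ have the same degree.

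For $S=A_m$, the covering block of $S_m$ is then EHZD. It is nilpotent by [MN], and so $b$ is nilpotent.

In the sporadic groups that remain, a non-principal non-nilpotent $2$-block has four height zero characters, and the largest of their degrees occurs once [La, Mac]. Then $A$ fixes that character and one of the other three, a contradiction.

The other groups are $3.A_6$, $3_1.U_4(3)$ and $3_2.U_4(3)$. Each has one block of positive defect over $\lambda$. It contains unique characters of degrees $9,15$, of degrees $15,21$, and of degrees $189,729$, respectively [At]. This is again a contradiction.

**Suppose $p$ is odd.** By (F7), $b$ is not EHZD. By Lemmas 6.1 and 6.2, its non-invariant height zero characters have one degree $d_0$, and its invariant ones have degree $2d_0$.

We claim that $b$ has abelian defect groups. For $A_m$ and $2.A_m$, the covering blocks of $S_m$ and $2.S_m$ are EHZD, so the claim follows from [MN] and [Gr, §3].

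For the other groups, the non-principal faithful blocks with non-abelian defect groups are as follows [At, MA]. There is one such block in each case, of maximal defect.

| $S$ | $p$ | two height zero degrees |
|---|---|---|
| $2.M_{12}$ | 3 | 10, 32 |
| $2.J_2$ | 3 | 14, 50 |
| $2.HS$ | 5 | 56, 176 |
| $2.Suz$ | 3 | 220, 364 |
| $2.Fi_{22}$ | 3 | 352, 2080 |
| $2.U_6(2)$ | 3 | 56, 176 |
| $2.O_8^+(2)$ | 3 | 8, 56 |
| $2.G_2(4)$ | 3 | 104, 364 |
| $2.F_4(2)$ | 3 | 52, 2380 |

The one further case is $2.{}^2E_6(2)$ with $p=3$, where $2432$ is a height zero degree and neither $1216$ nor $4864$ is a degree. None of these blocks has height zero degree set $\{d_0,2d_0\}$. This proves the claim.

Let $\sigma\in\mathrm{Aut}(S)$ be a $2$-element representing the generator of $A$. Then $\sigma^2$ is conjugation by some $s\in S$, and $s^\sigma=sz$ with $z\in Z(S)$ and $z^2=1$. Adjoin a central element $y$ with $y^2=z$. Put $\tilde S=(S\langle y\rangle)\rtimes\langle x\rangle$, where $x$ has order $4\,o(\sigma)$ and acts as $\sigma$. Extend $\sigma$ by $y\mapsto y$ and $x\mapsto xy$. Its square is still conjugation by $s$, so $\langle\mathrm{Inn}(S),\sigma\rangle$ acts on $\tilde S$.

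The characters of $\tilde S$ over $\theta$ have degree $|A:A_\theta|\theta(1)$. So the blocks covering $b$ are EHZD with abelian defect groups, hence nilpotent. Write $N=S^n/Z_1$. Then $\tilde N=\tilde S^n/Z_1$ contradicts Lemma 4.1.

From now on, $S$ is a central quotient of a simply connected group of Lie type $\hat S$, and we inflate $b$ to $\hat S$. We use [GM] for Deligne–Lusztig theory.

### 7.3 Defining characteristic

Let $\hat S$ be defined over $\mathbb F_q$ with $q=p^f$. The block $b$ contains all characters of $p'$-degree over $\lambda$. By §7.1, $Z(S)\ne1$.

Let $T$ be a maximal torus whose class is stable under automorphisms. The virtual character $\sum_{\vartheta\in\mathrm{Irr}(T|\lambda)}R_T(\vartheta)$ is $P$-invariant and has $p'$-degree. So it has an admissible constituent $\theta_T$. For types with nontrivial centre, all characters of $p'$-degree are semisimple [Ma2, Theorem 6.8]. Hence $\theta_T(1)=|\hat S^*:C_{\hat S^*}(s)|_{p'}$ for some $1\ne s\in T^*$.

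For $SL_2(q)$ we obtain degrees $(q+1)/i$ and $(q-1)/j$ with $i,j\in\{1,2\}$. By Lemma 6.1, the odd one of the two numbers $(q\pm1)/2$ divides $f$. This is impossible for $q\ge5$.

In all other cases, let $e\ge3$ be maximal such that the cyclotomic polynomial $\Phi_e$ divides the order polynomial. Let $\ell$ be a primitive prime divisor of $p^{ef}-1$. For $SL_3(4)$, the only case with nontrivial centre where none exists, take $\ell=7$. Then $\ell\nmid|\mathrm{Out}(S)|$.

If $T$ contains a Sylow $\Phi_e$-torus, then $\ell\nmid\theta_T(1)$. If $T$ is maximally split, then $\ell\mid\theta_T(1)$. Indeed, by the order formulae, $\Phi_e$ divides the order polynomial of no proper connected centraliser containing $T^*$. This contradicts Lemma 6.1.

### 7.4 Unipotent blocks

Let the defining characteristic be $r\ne p$. The $a$-value of a unipotent character is the order of vanishing at $0$ of its degree polynomial.

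**Lemma 7.1.** *Let $J$ be the group of $\mathbb F_{q_1}$-points of a simple adjoint group in characteristic $r$. Let $\beta$ be a unipotent $p$-block of $J$ of positive defect. Then $\beta$ contains height zero unipotent characters $\eta^+,\eta^-$, fixed by all automorphisms of $p$-power order, with*
$$\eta^-(1)_r/\eta^+(1)_r>q_1,$$
*except in type $A_1$, where they are $1$ and $\mathrm{St}$. If $q_1\equiv\pm1\pmod p$, each is the only member of $\beta$ in its Lusztig family.*

*Proof.* We use the description of unipotent blocks and their defects in [BMM, CE, En]; see also [MN, §7]. If $\beta$ contains $1$ and $\mathrm{St}$, take these. This covers $A_1$, $G_2$, ${}^3D_4$, the classical types for $p=2$, and $D_4$ for $p=3$. In the remaining cases, automorphisms of $p$-power order fix all unipotent characters.

*Type $A$, twisted or not.* Let $\beta$ have $e$-core $\kappa$ with $m$ parts, and weight $w$. Put $h=ew$. Take the partitions $\kappa+(h)$ and $\kappa\cup(1^h)$. By the hook formula both have height zero, and the ratio is $q_1^{h(h-1)/2+hm}$. The exponent exceeds $1$ outside type $A_1$.

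*Types $B,C,D$, twisted or not.* Let $e$ be the order of $q_1^2$ modulo $p$. The block consists of the symbols obtained from a core $\kappa$ by adding $w$ hooks, or $w$ cohooks, of length $e$. Put $h=ew$, and shift $\kappa$ sufficiently far. Let $y$ be the least integer missing from at least one row, and let $m$ be the number of entries $\ge y$.

Obtain $\eta^+$ by raising a largest entry by $h$. Obtain $\eta^-$ by moving an entry $y-h$ to the vacancy $y$. In the cohook case the row changes $w$ times. Both characters have height zero by the hook formula.

Up to a constant, the $a$-value is the sum of the minima of all pairs of entries. So
$$a(\eta^-)-a(\eta^+)=h(h-1+m).$$
The powers of $2$ in the two denominators differ by a factor at most $2$. It therefore suffices that $h(h-1+m)\ge3$. If $m=0$, then $h$ is the rank in type $D$, so $h\ge4$. If $h=1$, then $\kappa$ has rank $\lfloor m^2/4\rfloor$, and $m\le2$ would give type $B_1$, $D_1$ or $D_2$. All other cases are immediate.

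*Exceptional types.* By the tables in [BMM, En, Ca], each remaining block has two height zero unipotent characters whose $a$-values differ by at least $5$. All denominators divide $120$, so the ratio is at least $q_1^5/8>q_1$. The same bound holds for arbitrary members of their two families.

For the last assertion, families are singletons in type $A$ and for $1$ and $\mathrm{St}$. In the other cases with $q_1\equiv\pm1$, the characters $\eta^\pm$ can be taken to correspond, up to Ennola duality, to the index and sign characters of the Hecke algebra. They are then the unique unipotent characters in $\beta$ of least and greatest $a$-value. ∎

### 7.5 Non-defining characteristic

Let $\hat S$ be defined over $\mathbb F_q$, with $q=r^f$, and exclude the Suzuki and Ree groups for now. We have
$$|A|_r\le(6f)_r\le q.\tag{1}$$

Choose a regular embedding $\hat S\trianglelefteq X=\mathbf X^F$ on which $\mathrm{Aut}(\hat S)$ acts. If the simply connected algebraic group has trivial centre, take $\mathbf X$ to be that group. Otherwise take its central product with a maximally split torus.

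For semisimple $x\in\mathbf X^{*F}$ with centraliser $\mathbf C$, write $\eta\mapsto\chi_\eta$ for the Digne–Michel bijection from the unipotent characters of $\mathbf C^F$ to $\mathcal E(X,x)$. It multiplies degrees by $(|X|/|\mathbf C^F|)_{r'}$ and is equivariant for automorphisms [CS, Theorem 3.1]. We use the following result.

> **[KM2, Theorem 1].** If $\eta,\eta'$ lie in the same block, then so do $\chi_\eta,\chi_{\eta'}$, except possibly when $X=E_8(q)$ and $q\equiv-1\pmod p$.

The exception can arise only if $x_{p'}$ is isolated. Otherwise the theorem applies to a proper Levi subgroup, from which Lusztig induction preserves blocks [Br].

The number of blocks of $X$ covering $b$ is prime to $p$, so $P$ fixes one of them, say $\tilde b\subseteq\mathcal E_p(X,s)$. Call $\chi\in\mathrm{Irr}_0(\tilde b)$ *good* if it is $P$-invariant and trivial on $Z(X)_p$. Good characters exist by (F4).

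By (F4), a good character has a $p'$-number of constituents in $b$, all of height zero. So one of them is admissible, and its degree has the same $r$-part. By Lemma 6.1,
$$\chi'(1)_r\le|A|_r\,\chi(1)_r\quad\text{for all good }\chi,\chi'.\tag{2}$$

Take a good $\chi=\chi_\eta\in\mathcal E(X,st)$, where $t$ is a $p$-element commuting with $s$. Put $\mathbf C=C_{\mathbf X^*}(st)$, and let $\mathbf L$ be dual to $C_{\mathbf X^*}(Z^\circ(\mathbf C))$.

**Step 1.** *We may assume that $t=1$ or $t\notin Z^\circ(\mathbf C)$.*

If $t\in Z^\circ(\mathbf C)$, then $\chi=\pm R_{\mathbf L}^{\mathbf X}(\hat t\psi)$ with $\psi\in\mathcal E(\mathbf L^F,s)$. These data are determined by $\chi$ up to conjugacy. So $\Psi=\pm R_{\mathbf L}^{\mathbf X}(\psi)$ is $P$-invariant, and $\Psi^\circ=\chi^\circ$. The $\tilde b$-part of $\Psi$ has degree $\chi(1)$. It therefore has a good constituent, which lies in $\mathcal E(X,s)$.

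Write $\eta=\bigotimes\eta_j$ according to the factors $J_j(q^{k_j})$ of the adjoint quotient of $\mathbf C$.

**Step 2.** *Some $\eta_j$ has positive defect.*

If $t\notin Z^\circ(\mathbf C)$, the finite simply connected form of some factor has centre of order divisible by $p$. No unipotent character of that factor has defect zero.

Suppose $t=1$ and all $\eta_j$ have defect zero. Then $\psi$ has central defect. By [Br], Lusztig induction gives a bijection from its block to $\tilde b$. So all characters of $\tilde b$ have the same degree, and $\tilde b$ is nilpotent [OT].

Let $\tilde S/\hat S$ be the $p'$-part of $X/\hat S$. By (F1), $\tilde S$ has a nilpotent block covering $b$. Writing $N=\hat S^n/Z_1$, the group $\tilde S^n/Z_1$ contradicts Lemma 4.1.

Now replace each $\eta_j$ of positive defect by the character $\eta_j^\pm$ of Lemma 7.1, making the same choices on conjugate factors. This gives $\eta^\pm$ in the block of $\eta$, and $P$-invariant characters $\chi^\pm=\chi_{\eta^\pm}$.

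**Step 3.** *A contradiction outside the $E_8$ exception.*

Here $\chi^\pm\in\tilde b$ and $\chi^\pm(1)_p\le\chi(1)_p$, so both characters are good. By (1), (2) and Lemma 7.1, exactly one $\eta_j$ has positive defect, its factor is $A_1(q)$, and $|A|_r=q$. Thus $q\in\{2,4\}$, or $\hat S$ is $D_4(3)$ or ${}^3D_4(3)$.

For $D_4(3)$ we must have $p=2$. Then $\mathbf C$ has type $A_1$, so it is a Levi subgroup with connected centre, and $t=1$. The order of $(Z(\mathbf C)/Z(\mathbf X^*))^F$ is a product of factors $3\pm1$. So the odd-order element $s$ is central in $\mathbf X^*$, which is absurd.

In the other cases, the diagonal automorphisms form a normal Hall subgroup $\Delta$ of $\mathrm{Out}(\hat S)$, of order $1$, $3$ or $5$. All factors of $\mathbf C$ are classical, so $\chi^+$ and $\chi^-$ determine each other through their Deligne–Lusztig multiplicities. This correspondence commutes with automorphisms and with multiplication by linear characters.

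Hence their sets of constituents in $b$ have the same size and the same stabiliser in $\mathrm{Out}(\hat S)$. Either both sets are singletons, or $\Delta$ acts regularly on both. In the second case the point stabilisers are conjugate, by Schur–Zassenhaus. So we can choose admissible constituents $\theta,\theta'$ with $A_\theta=A_{\theta'}$ and $\theta'(1)=q\theta(1)$.

If $q\le3$, then $A$ embeds in $S_3$, and we take $A_1=A$. If $q=4$, then $A$ embeds in $S_3\times C_2$ or $C_5\rtimes C_4$, so it has a subgroup $A_1$ of index at most $2$ with cyclic Sylow subgroups. Both cases contradict Lemma 6.2(a).

For the remaining groups we need two identities. Let $\chi_s$ be the semisimple character in $\mathcal E(X,s)$. The formula $R_T(s)^\circ=|T|_p^{-1}\sum_{u\in T_p^*}R_T(su)$ gives
$$\langle\chi_\eta^\circ,\chi_s\rangle=\pm\langle\eta^\circ,1\rangle.\tag{3}$$
When $t=1$, it also gives
$$\langle\chi_\eta^\circ,\chi_\rho\rangle=\langle\eta^\circ,\rho\rangle\tag{4}$$
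for every uniform unipotent class function $\rho$, where $\rho\mapsto\chi_\rho$ is extended linearly.

Recall also that if $\alpha,\alpha'$ lie in one block of a group $Y$ and $\alpha$ has height zero, then $\langle\alpha^\circ,\alpha'\rangle$ has the same $p$-part as $\alpha'(1)/|Y|$ [Na, Chapter 3].

**Step 4.** *The case $X=E_8(q)$, $q\equiv-1\pmod p$, with $s$ isolated.*

Here $|A|$ divides $f$. If $s=1$, Lemma 7.1 applied to $b$ contradicts (2). So $s\ne1$.

Suppose $t\ne1$. Then $Z(\mathbf C)/Z^\circ(\mathbf C)$ has an $F$-fixed element of order $p$. Since $s\ne1$, the list of centralisers in $E_8$ leaves the following possibilities:

* $p=2$, and all factors of $\mathbf C$ are classical;
* $p=3$, and $\mathbf C$ has type $A_2^3$, $A_2^3A_1$, $A_5A_2$, $A_5A_2A_1$ or $A_8$;
* $p=5$, and $\mathbf C$ has type $A_4^2$.

For odd $p$, each factor other than $A_1$ has a central element of order $p$ in its finite simply connected form. So in every case $\mathbf C^F$ has only one unipotent block. By (3), $\chi_s\in\tilde b$. This character is good, since $\chi_s(1)_p$ divides every degree in $\mathcal E_p(X,s)$. We may therefore assume $t=1$.

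Let $\rho=\sum\xi(1)\xi$, summed over the family of $\eta^\pm$. This is a family component of the regular character, so it is uniform. By (4) and Lemma 7.1,
$$\sum_\xi\xi(1)\langle\chi^\circ,\chi_\xi\rangle=\eta^\pm(1)\langle\eta^\circ,\eta^\pm\rangle.$$
The right side has $p$-part at most $(\eta(1)^2/|\mathbf C^F|)_p$. Each nonzero term on the left has $p$-part at least this, with equality exactly when $\chi_\xi\in\mathrm{Irr}_0(\tilde b)$. Counting $P$-orbits, each of the two families contributes a good character.

The $r$-part of the degree is constant on families of classical factors. For exceptional factors of positive defect, the bound in Lemma 7.1 holds throughout the families. An exceptional factor of defect zero occurs only for $\mathbf C=E_7A_1$ or $E_6A_2$. In the first case the family is that of $\phi_{512,11}$, whose denominators all equal $2$. In the second case $r\neq3$, so the $r$-part varies by a factor at most $2$ in the family, while $A_2$ contributes $q^3$.

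In all cases the $r$-parts of the two good characters have ratio at least $q>f$. This contradicts (2).

### 7.6 Suzuki and Ree groups

Here $q^2=r^f$ and $|A|$ divides $f$. The block $b$ contains some $\chi_\eta\in\mathcal E(S,s)$ with $s$ a $p'$-element. The factors of the centraliser of $s$ have type $A_1$, ${}^2A_2$, ${}^2B_2$, ${}^2G_2$ or ${}^2F_4$. Their unipotent blocks are known [BMM, Ma1; MN, §7], and there are three possibilities.

* $\eta$ has central defect. Then $b$ is nilpotent, as in Step 2 of §7.5.
* $\eta$ has non-central defect and lies in the principal block, which also contains $\mathrm{St}$. By (3), $b$ contains the semisimple and regular characters of $\mathcal E(S,s)$.
* $S={}^2F_4(q^2)$ and $s=1$. The unipotent characters of $b$ are the two members of a Harish-Chandra series above a cuspidal character of ${}^2B_2$.

The first case is impossible. In the other two, the two characters have height zero and are $A$-invariant. Their degree ratio is a nontrivial power of $q^2>f$, contradicting Lemma 6.1.

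No component $S$ can exist. So there is no counterexample, and the Theorem is proved. ∎
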